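\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dY}{\mathrm{d}Y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}

\title{Helical long-range order in frustrated $S^2$-valued spin systems}
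\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the helical XY model with $S^2$-valued spins on $\Z^d$, $d\ge3$, has a helical phase at all sufficiently low positive temperatures. There is a Gibbs state in which all spins are close in mean square to one fixed helix, so that the spins and the vector chirality have long-range order. The pitch takes incommensurate values, and the Gibbs state invariant under translations and rotations is unique. Order and uniqueness hold for every finite-range bilinear interaction of $S^1$- or $S^2$-valued spins with a nondegenerate helical ground state. They follow from a general theorem on the breaking of a compact, possibly non-abelian, symmetry group. Its proof is a self-contained renormalization argument which uses neither reflection positivity nor correlation inequalities.
\end{abstract}

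\section{Introduction}

Competing exchange interactions can make the spins of a magnet wind along a helix whose period is unrelated to the lattice. This explanation of helimagnetism goes back to 1959 \cite{Kaplan,Villain,Yoshimori}. The helical ground states are easy to find. In this paper we prove that their order survives at positive temperature.

\medskip

The basic example is the helical XY model. A configuration is a map $u:\Z^d\to S^2$, and its energy is
\begin{equation}\label{HXY}
H(u)=-\sum_{x\in\Z^d}\Big(J_0\,u_x\cdot u_{x+e_1}-J_1\,u_x\cdot u_{x+2e_1}+J_2\sum_{i=2}^d u_x\cdot u_{x+e_i}\Big),
\end{equation}
with $J_0,J_1,J_2>0$. If $J_0<4J_1$, the ground states are the rotations of the helix $(\cos q\cdot x,\sin q\cdot x,0)$, where $q=(q_1,0,\dots,0)$ and $\cos q_1=J_0/4J_1$. The axis of the helix is the direction of the vector chirality $u_x\times u_{x+e_1}$.

The low-energy configurations of \eqref{HXY} have been studied by $\Gamma$-convergence near the point $J_0=4J_1$, in dimensions one and two. For $S^1$-valued spins, Cicalese and Solombrino \cite{CS} computed the positive cost of a change of chirality; see \cite{CFO} for a related planar model. For $S^2$-valued spins, Cicalese, Ruf and Solombrino \cite{CRS} showed that this cost vanishes at the same scale, because the axis can turn slowly. A positive cost reappears if the spins are tied to finitely many circles \cite{CRS,CReS}. Thus the chirality of the isotropic model is not protected by a surface tension. These works leave open the question which motivates them, namely the phase diagram. For $d\le2$ every Gibbs state is $SO(3)$-invariant \cite{DS}, so a helical phase can only exist for $d\ge3$.

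The difficulty is that there are few ways to prove that a continuous symmetry is broken. Infrared bounds \cite{FSS,FILS} need reflection positivity, which is not available for \eqref{HXY} in the direction $e_1$. The methods of \cite{FS,KK} are abelian, and that of \cite{GS} concerns disordered systems on the Nishimori line. Balaban's renormalization group \cite{Bal1,Bal2,BO} treats the ferromagnetic $N$-vector model in a long series of papers; see \cite{GO} for a discussion. The recent results \cite{Han,OAI} also concern ferromagnets. A robust proof of continuous symmetry breaking is listed as a challenge in \cite[Section 4.7]{Aiz}. Uniqueness of invariant states is a known difficulty for non-abelian models even when reflection positivity holds \cite[Remark 4]{GM}. We know of no earlier proof of incommensurate helical order at positive temperature for \eqref{HXY} in $d=3$, with spins in either $S^1$ or $S^2$.

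\medskip

Let $d\ge3$ and $J_0<4J_1$. We show in Theorem \ref{helical} that for every large inverse temperature $\beta$ there are a wave vector $q_\beta$ close to $q$ and a Gibbs state in which
\begin{equation}\label{intro:order}
\sup_{x\in\Z^d}\E\,\big|u_x-(\cos q_\beta\cdot x,\ \sin q_\beta\cdot x,\ 0)\big|^2\le4\beta^{-9/10}.
\end{equation}
Every translation-invariant Gibbs state has long-range order at the same wave vector, and exactly one of them is rotation invariant. The same holds for all finite-range couplings with a nondegenerate helical ground state. In \eqref{HXY} the pitch varies continuously with $J_0$ at fixed temperature, so incommensurate phases do occur (Corollary \ref{pitch}).

These statements follow from Theorem \ref{general}, which concerns spins in a compact Lie group. Its hypotheses are smoothness, a quadratic lower bound on the energy and a discrete symmetry. They are stable under small perturbations which respect the symmetries. The theorem does not cover collinear order of $S^2$-valued spins, where a continuous subgroup stays unbroken, and our temperature threshold is not uniform as $J_0\to4J_1$.

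\medskip

The proof iterates a block spin transformation. Expanding around a background field and treating large fields separately are ideas of Gaw\k{e}dzki and Kupiainen \cite{GK} and of Balaban \cite{Bal1,Bal2}. We use no cluster expansion. The variables of the finer scales are kept as hidden spins, so that the interaction always has finite range. Their free energy is regarded as a function of arbitrary link variables, which need not come from a spin configuration. This lets us erase a defect regardless of its topology. Three properties of the hidden spins then reproduce themselves: their free energy is nearly quadratic at small fields, it lies above its tangent planes there up to a small error, and they can be resampled by a local rule which forgets its input. The pitch is corrected at every step.

\section{The energy and its frame representation}

\subsection{Notation}

Throughout, $d\ge3$. Distances in $\Z^d$ are taken in the maximum norm. We write $S[t]$ for the set of sites within distance $t$ of $S$, $x[t]$ for $\{x\}[t]$, $\#S$ for the cardinality, and $\tau_x$ for translations. Vectors and matrices carry the Euclidean norm $|\cdot|$ and its scalar product. For fields, $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $\ell^2$. The standard basis of the spin space $\R^n$ is $\be_1,\dots,\be_n$. Gibbs states are understood in the DLR sense, with uniform a priori measure.

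\subsection{Helimagnets and frame models}

Let $n\in\{2,3\}$, and let $J:\Z^d\to\R$ be even and finitely supported. We consider
\begin{equation}\label{HJ}
H(u)=-\frac12\sum_{x,z}J(x-z)\,u_x\cdot u_z,\qquad u:\Z^d\to S^{n-1},
\end{equation}
under the following assumption on $\hat J(k)=\sum_xJ(x)e^{ik\cdot x}$.
\begin{itemize}
\item[(J)] Modulo $2\pi\Z^d$, the maximum of $\hat J$ is attained exactly at two points $\pm q$. The Hessian is negative definite there, and $4q\notin2\pi\Z^d$.
\end{itemize}
The last condition excludes collinear ground states and the degenerate ones of period four. The energy \eqref{HXY} satisfies (J) when $J_0<4J_1$.

We now describe the general class. Let $G\subset O(n)$ be a closed subgroup of positive dimension, with $n$ arbitrary, and let $\fg$ be its Lie algebra. Let $\Sigma\subset O(n)$ be a finite group which normalizes $G$ and is such that
\[
\ft:=\{A\in\fg:\ \sigma A\sigma^{-1}=A\text{ for all }\sigma\in\Sigma\}\quad\text{is abelian.}
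\]
A \emph{link field} $V$ assigns to each site $x$ an element $V_x=(V_{x,1},\dots,V_{x,d})\in G^d$. A field of \emph{frames} $Y:\Z^d\to G$ gives the link field $(\dY)_{x,i}=Y_x^{-1}Y_{x+e_i}$. We regard $U\in(\exp\ft)^d$ as a constant link field and put $U^x=U_1^{x_1}\cdots U_d^{x_d}$.

We call $(\Phi,U)$ \emph{$K$-admissible} if $U\in(\exp\ft)^d$ and $\Phi$ is a function of $(V_x)_{x\in0[K]}$ with the following properties. It is invariant under simultaneous conjugation by $\Sigma$, it satisfies $\|\Phi\|_{C^3}\le K$, and
\begin{equation}\label{coercive}
\sum_x\big(\Phi(\tau_xV)-\Phi(U)\big)\ge K^{-1}\sum_x|V_x-U|^2
\end{equation}
whenever $V=U$ outside a finite set. Here $K\ge1$ is an integer. The associated \emph{frame model} has energy $\sum_x\Phi(\tau_x\dY)$. It is invariant under $Y\mapsto\gamma Y$ for $\gamma\in G$. The role of $\Sigma$ is to ensure that the thermal corrections of $U_1,\dots,U_d$ still commute.

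\subsection{From spins to frames}

\begin{proposition}\label{reduction}
Assume (J). Let $G=SO(3)$ and $\Sigma=\{1,\mathrm{diag}(1,1,-1)\}$ if $n=3$, and $G=O(2)$ and $\Sigma=\{1\}$ if $n=2$. Let $U_i$ be the rotation by $q_i$ in the plane of $\be_1,\be_2$. There is $K$ such that for every $\beta\ge1$ there is a $K$-admissible pair $(\Phi,U)$ with the following property. The map $u_x=Y_x\be_1$ induces a bijection between the Gibbs states of the frame model and those of \eqref{HJ} at inverse temperature $\beta$. This bijection commutes with translations and with $G$.
\end{proposition}

\begin{proof}
Permuting the coordinates and changing the sign of $q$, we may assume that $q_1\in(0,\pi)$ and $\cos q_1\ne0$. Choose real $s_i,t_i$ with $e^{iq_i}=s_i+t_ie^{iq_1}$, and define functions on $\Z^d$ by
\[
f_1=\delta_{e_1}-2\cos q_1\,\delta_0+\delta_{-e_1},\qquad f_i=\delta_{e_i}-s_i\delta_0-t_i\delta_{e_1}\quad(2\le i\le d).
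\]
Their Fourier transforms vanish at $\pm q$. So for small $c>0$ the function $\frac12(\hat J(q)-\hat J)-c\sum_i|\hat f_i|^2$ is nonnegative, vanishes only at $\pm q$, and has a positive definite Hessian there. A nonnegative trigonometric polynomial with a positive definite Hessian at each zero is a sum of squares of real trigonometric polynomials. This is \cite[Theorem 9.5.3]{Mar}, applied to the torus. Since our function is even, we may split the coefficients of each square into real and imaginary parts. We obtain finitely many further real, finitely supported $f_j$, and constants $c_j>0$, such that $\frac12(\hat J(q)-\hat J)=\sum_jc_j|\hat f_j|^2$. Up to a constant,
\begin{equation}\label{sos}
H(u)=\sum_x\sum_jc_j\Big|\sum_zf_j(z)u_{x+z}\Big|^2 .
\end{equation}
For \eqref{HXY} this holds directly, with $f_1,\dots,f_d$ only, $c_1=J_1/2$ and $c_i=J_2/2$.

Let $\theta$ be the angle between $\be_1$ and $V_{0,1}\be_1$, and put $\cos\alpha=\be_2\cdot V_{0,1}\be_1/\sin\theta$. Let $\chi=\chi_0(\theta)^3$, where $0\le\chi_0\le1$ is smooth, equal to $1$ near $q_1$, and equal to $0$ near $0$ and $\pi$. With $I(t)=\int_{S^{n-2}}e^{-t(1-w_1)}\,dw$ we set
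\[
\Phi_0=\chi\,(1-\cos\alpha)+\beta^{-1}\log\frac{I(\beta\chi)}{I(\beta)} .
\]
Both terms are nonnegative. For $1\le j\le3$ we have $(\log I)^{(j)}(t)=O((1+t)^{-j})$. Hence $t\mapsto\log I(t^3)$ has a bounded third derivative on $[0,\infty)$, and by scaling $\Phi_0$ is bounded in $C^3$ uniformly in $\beta$. Let $V_{0\to z}$ be the product of the link variables along a fixed shortest path from $0$ to $z$. Define
\[
\Phi=\sum_jc_j\Big|\sum_zf_j(z)V_{0\to z}\be_1\Big|^2+\Phi_0+\sum_{i\ge2}|V_{0,1}V_{e_1,i}-V_{0,i}V_{e_i,1}|^2 .
\]
Then $\Phi\ge0=\Phi(U)$, and $\Phi$ is $\Sigma$-invariant.

For $V=\dY$ the first term gives \eqref{sos} and the last one vanishes. The term $\Phi_0(\tau_x\dY)$ depends only on $Y_x$ and $u_{x+e_1}$. The integral of $e^{-\beta\Phi_0}$ over the frames $Y_x$ with $Y_x\be_1=u_x$ does not depend on $u$. So the frame model is obtained from \eqref{HJ} by drawing the frames independently given $u$, with a kernel of finite range. This gives the bijection.

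To prove \eqref{coercive}, put $\varepsilon^2=\sum_{x\in0[1]}\Phi(\tau_xV)$. It suffices to show that $|V_0-U|\le C\varepsilon$ when $\varepsilon$ is small. We write $\approx$ for equality up to $O(\varepsilon)$. For $x\in0[1]$ the term with $f_1$ gives
\begin{equation}\label{three}
V_{x-e_1,1}^{-1}\be_1\approx2\cos q_1\,\be_1-V_{x,1}\be_1 .
\end{equation}
Taking norms and using $\cos q_1\ne0$, we get $\be_1\cdot V_{x,1}\be_1\approx\cos q_1$. The term $\Phi_0$ then gives $V_{x,1}\be_1\approx U_1\be_1$. Inserting this in \eqref{three}, we find $V_{x,1}^{-1}\be_1\approx U_1^{-1}\be_1$ for $x\in\{0,e_2,\dots,e_d\}$. An element of $G$ is determined by its action on two independent vectors, so $V_{x,1}\approx U_1$ at these sites. For $i\ge2$ the term with $f_i$ gives $V_{x,i}\be_1\approx U_i\be_1$ on $0[1]$. The last term of $\Phi$ then gives $V_{0,i}U_1\be_1\approx U_iU_1\be_1$. Hence $V_{0,i}\approx U_i$.
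\end{proof}

\section{Renormalization of the energy}\label{sec:RG}

From now on the constants $C,c>0$ depend only on $d,G,\Sigma,K$, and $\beta$ is large in terms of these data. We attach to $\beta$ the parameters
\begin{equation}\label{parameters}
p=\beta^{1/(100d)},\qquad N=\lceil\beta^{\kappa}\rceil,\qquad P=p^2N^{-1/10},\qquad\lambda=e^{\sqrt{\log\beta}},\qquad r=\lambda^{10}.
\end{equation}
The symbol $N^{O(1)}$ denotes a power of $N$ whose exponent depends only on $d$. Only finitely many such powers occur. We fix $\kappa=\kappa(d)>0$ so small that all of them are at most $p^{1/4}$. Fixed powers of $\lambda$ and $r$ are $\beta^{o(1)}$, and so are smaller than any positive power of $N$. We call a quantity \emph{negligible} if it is smaller than any power of $1/\beta$; examples are $e^{-c\lambda}$ and $e^{-cN}$.

We fix a smooth map $\Log:G\to\fg$ which commutes with conjugation and equals the logarithm near $1$.

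\subsection{Systems with hidden spins}

A \emph{system} at inverse temperature $\beta$ consists of the following data:
\begin{itemize}
\item a space $X=G^j$, $j\ge0$, of hidden spins, with Haar measure;
\item a Borel function $b:X\to\{0,1\}$, the \emph{flag}, which takes the value $0$ and takes each of its values on a set of positive measure;
\item a continuous function $\Psi(V,\xi)$ of a link field $V$ and of $\xi\in X^{\Z^d}$, which depends only on the sites in $0[K]$ and has $C^3$ norm in $V$ at most $\beta^4$;
\item a reference field $U\in(\exp\ft)^d$.
\end{itemize}
Both $b$ and $\Psi$ are required to be invariant under conjugation by $\Sigma$. A site is \emph{flagged} if $b(\xi_x)=1$. A Gibbs state of the system is a Gibbs state for $(Y,\xi)$ with weight $\exp(-\sum_x\Psi(\tau_x\dY,\tau_x\xi))$.

An \emph{environment} is a pair $(V,b)$, where $V$ is any link field and $b\in\{0,1\}^{\Z^d}$. For a finite set $\Lambda$ and a boundary condition $\xi=\eta$ outside $\Lambda$, we define
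\[
W(V,b)=W^\eta_\Lambda(V,b)=-\log\int_{X^\Lambda}\mathbf 1\{b(\xi_x)=b_x\ \forall x\in\Lambda\}\exp\Big(-\sum_{x\in\Lambda[K]}\Psi(\tau_xV,\tau_x\xi)\Big)d\xi .
\]
When this is finite, $\mu^\eta_\Lambda(\cdot\,|V,b)$ denotes the corresponding probability measure.

We use the coordinates $a_{x,i}=\sqrt\beta\Log(V_{x,i}U_i^{-1})$, and write $\partial_x$ for a derivative in $a_x$ along a unit vector. We say that $V$ is \emph{$s$-small} on $S$ if $V_{x,i}=\exp(a_{x,i}/\sqrt\beta)U_i$ and $|a_x|\le s$ on $S$. The set $S$ is \emph{regular} if $S\subset\Lambda$, $b=0$ on $S$, and $V$ is $p$-small on $S$.

The system is \emph{controlled} if there is a symmetric translation-invariant operator $\cQ$ on $\ell^2(\Z^d;\fg^d)$, of range at most $r$ and with $\lambda^{-1}\le\cQ\le\lambda$, such that the following hold for all $\Lambda$ and $\eta$.
\begin{itemize}
\item[(A)] If $\{x_1,\dots,x_j\}[r]$ is regular, then
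\[
\Big|\partial_{x_1}\cdots\partial_{x_j}\Big(W-\frac12\la a,\cQ a\ra\Big)\Big|\le
\begin{cases}\beta^{-1/5}&\text{if }j=1,2,\\ \beta^{-1/4}&\text{if }j=3.\end{cases}
\]
\item[(B)] Let $S[r]\subset\Lambda$, and let $(V,b)$ and $(\tilde V,\tilde b)$ agree outside $S$. Suppose that $\tilde b=0$ and $\tilde V$ is $p/2$-small on $S[r]$. Then
\[
W(V,b)-W(\tilde V,\tilde b)\ge\la\cQ\tilde a,a-\tilde a\ra+\frac{\cE}{4\lambda}-\#S,
\]
where $\cE=\sum_{x\in S}\cE_x$ and $\cE_x=\beta|V_x-\tilde V_x|^2+Pb_x$.
\item[(C)] There is a random map $(V,\xi)\mapsto F_\Lambda(V,\xi)\in X^{\Z^d}$ which changes neither the flags nor the hidden spins outside $\Lambda$, and which leaves every $\mu_\Lambda^\eta(\cdot\,|V,b)$ invariant. Its value at $x$ depends on $(V,\xi)$ only through the restriction to $x[r]$. If $x[r]$ is regular for the flags of both $\xi$ and $\tilde\xi$, then
\[
\mathbb P\big(F_\Lambda(V,\xi)_x\ne F_\Lambda(V,\tilde\xi)_x\big)\le\beta^{-1}.
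\]
\end{itemize}

\begin{lemma}\label{start}
If $(\Phi,U)$ is $K$-admissible, the system with no hidden spins, $b=0$ and $\Psi=\beta\Phi$ is controlled.
\end{lemma}

\begin{proof}
Property (C) is trivial. By \eqref{coercive}, $U$ is a critical point of $\sum_x\Phi\circ\tau_x$, and the Hessian $\cQ$ satisfies $c\le\cQ\le C$. Third derivatives of $W$ in $a$ are $O(\beta^{-1/2})$, so Taylor's formula gives (A).

For (B), write $V=g\tilde V$ and $\tilde V=e^AU$ link by link. The function
\[
\Phi(ge^AU)-\Phi(e^AU)-\Phi(gU)+\Phi(U)
\]
vanishes if $g=1$ or $A=0$. It is therefore a bilinear form in $(\Log g,A)$, up to an error $C|g-1||A|(|g-1|+|A|)$. Since $U$ is critical, the translates of this form add up to $\la\cQ A,\Log g\ra$. Also $\sqrt\beta\Log g=a-\tilde a+O(p|g-1|)$. Applying \eqref{coercive} to $gU$, we get
\[
W(V,0)-W(\tilde V,0)\ge\la\cQ\tilde a,a-\tilde a\ra+K^{-1}\cE-\beta^{-1/3}(\cE+\#S).\qedhere
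\]
\end{proof}

\begin{lemma}\label{local}
Assume (C).
\begin{itemize}
\item[(i)] Consider two choices of $(\Lambda,\eta,V,b)$ for which $S[20r]$ is regular and the link fields agree on $S[20r]$. The two laws of $\xi|_S$ differ by at most $\beta^{-19}\#S$ in total variation.
\item[(ii)] Let $S=\{x_1,\dots,x_j\}$ with $j\le3$, and let $S[21r]$ be regular. Then $\partial_{x_1}\cdots\partial_{x_j}W$ is determined by $V|_{S[21r]}$ up to an error $\beta^{-6}$. Its modulus is at most $\beta^{-6}$ if $S$ has diameter at least $50r$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply $k$ independent copies of $F_\Lambda$ to two inputs. A disagreement at $x$ after the last step requires a disagreement in $x[r]$ before it, and has conditional probability at most $\beta^{-1}$. So, if $x[kr]$ is regular,
\begin{equation}\label{iterate}
\mathbb P(\text{the outputs differ at }x)\le\big((2r+1)^d\beta^{-1}\big)^k .
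\end{equation}
For (i) we may condition so that $\Lambda=S[20r]$ in both cases. We take samples of the two measures as inputs and use $k=20$.

The derivative in (ii) is a sum of joint cumulants of at most three local functions, each bounded by $C\beta^4$. So the first claim follows from (i). If the diameter is at least $50r$, one of the points, say $x_1$, is at distance at least $25r$ from the others. The derivative is then the covariance of a function of the spins in $x_1[2K]$ with a function of the spins outside $x_1[21r]$. By (i) it is $O(\beta^{12-19})$.
\end{proof}

\subsection{The block transformation}

For the rest of Section \ref{sec:RG} we fix a controlled system. We build from it a system at
\[
\beta'=\beta N^{d-2},
\]
whose data and parameters carry a prime. We call its sites coarse and those of the given system fine. From \eqref{parameters},
\begin{equation}\label{compare}
p'\le pN^{1/100},\qquad P'\le PN^{1/50}\le p^2,\qquad\lambda'\ge\lambda\log^2\beta .
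\end{equation}

Let $B_y=Ny+\{0,\dots,N-1\}^d$. For $x\in B_y$ put $\dot x=x-Ny$, and for a matrix-valued field $f$ put $\check f_x=U^{\dot x}f_xU^{-\dot x}$. Given fine frames $Y$, we draw independent coarse frames $Y'_y\in G$ with density proportional to
\begin{equation}\label{kernel}
\exp\Big(\beta'\Big\la Y'_y,\ N^{-d}\sum_{x\in B_y}Y_xU^{-\dot x}\Big\ra\Big),\qquad\text{and write}\qquad Y_x=Y'_yU^{\dot x}h_x .
\end{equation}
The new hidden spin is $\xi'_y=(h_x,\xi_x)_{x\in B_y}$. For any coarse link field $V'$ we define a fine link field $V=V(h,V')$ by
\begin{equation}\label{links}
V_{x,i}=h_x^{-1}V^0_{x,i}h_{x+e_i},\qquad
V^0_{x,i}=\begin{cases}U_i&\text{if }x,x+e_i\in B_y,\\ U^{-\dot x}V'_{y,i}U_i^{-N}U^{\dot x}U_i&\text{if }x\in B_y,\ x+e_i\notin B_y.\end{cases}
\end{equation}
Then $V(h,\dY')=\dY$. We set
\[
m_y=N^{-d}\sum_{x\in B_y}\check h_x,\qquad\Theta(m)=\log\int_Ge^{\beta'\la m,\gamma-1\ra}d\gamma,\qquad
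\Psi'=\Theta(m_0)+\sum_{x\in B_0}\Psi(\tau_xV,\tau_x\xi).
\]
The normalized density in \eqref{kernel} is $e^{-\Theta(m_y)}$. Hence \eqref{kernel} sends translation-invariant Gibbs states to translation-invariant Gibbs states for $\Psi'$. The function $\Psi'$ has range $1$, is $\Sigma$-invariant, and has norm at most $CN^d\beta^4\le\beta'^4$.

Put $\phi_x=\sqrt\beta\Log h_x$. We define the new flag by declaring that $b'_y=0$ if and only if
\begin{equation}\label{flag}
\sum_{x\in B_y}b_x\le N^{1/4},\qquad\text{and}\qquad h_x=e^{\phi_x/\sqrt\beta}\ \text{ with }\ |\phi_x|\le\frac p{8d}\ \text{ for all }x\in B_y .
\end{equation}

\begin{proposition}\label{step}
There is $s\in\ft^d$ with $|s|\le1$ such that the new system, with reference field $U_i'=\exp(s_i/\sqrt{\beta'})U_i^N$, is controlled.
\end{proposition}

The three properties are proved in Lemmas \ref{mixing}, \ref{recenter} and \ref{large}. Until $U'$ is chosen we use the coordinates $a^\circ_{y,i}=\sqrt{\beta'}\Log(V'_{y,i}U_i^{-N})$. A set of coarse sites is \emph{quiet} if it lies in the coarse volume $\Lambda'$, and on it $b'=0$ and $V'$ is $2p'$-small in these coordinates. On quiet blocks whose neighbors are quiet, the fine link field is $p/2$-small.

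Let $\Lambda$ be the union of the blocks of $\Lambda'$. Integrating over $\xi$ first, we get
\begin{equation}\label{effective}
e^{-W'(V',b')}=\sum_b\int e^{-\cH(h,b;V')}dh,\qquad\cH=W\big(V(h,V'),b\big)+\sum_{y\in\Lambda'}\Theta(m_y),
\end{equation}
where $(h,b)$ ranges over the configurations in $\Lambda$ compatible with $b'$. We have omitted from $\cH$ terms which involve $h$ only on $\Lambda^c[1]$ and $V'$ only outside $\Lambda'$. None of the estimates below varies them.

The linearization of \eqref{links} and of $m_y$ involves the operators
\[
(\nabla_U\phi)_{x,i}=U_i\phi_{x+e_i}U_i^{-1}-\phi_x,\qquad(\Pi\phi)_y=N^{-(d+2)/2}\sum_{x\in B_y}\check\phi_x,
\]
and $(\iota a^\circ)_{x,i}=N^{-(d-2)/2}U^{-\dot x}a^\circ_{y,i}U^{\dot x}$ on the links from $B_y$ to $B_{y+e_i}$, with $\iota a^\circ=0$ on all other links. Since the exponent in $\Theta$ is $C\beta'$-Lipschitz in $\gamma$,
\begin{equation}\label{laplace}
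\Theta(m)=\beta'\max_{\gamma\in G}\la m,\gamma-1\ra+O(\log\beta).
\end{equation}
For $m=1+Z$ near $1$ the maximum is nondegenerate and equals $\frac12|Z_\fg|^2+O(|Z|^3)$, where $Z_\fg$ is the projection on $\fg$. By Laplace's method, the remainder in \eqref{laplace} is then a constant plus a function bounded in $C^3$ uniformly in $\beta$. Consequently, on quiet blocks,
\begin{equation}\label{linear}
a=\nabla_U\phi+\iota a^\circ+O(\beta^{-2/5}),\qquad\Theta(m_y)=\Theta(1)+\tfrac12|(\Pi\phi)_y|^2+O(\beta^{-2/5}),
\end{equation}
and the logarithm of the Haar density in the variable $\phi_x$ is a constant plus $O(\beta^{-2/5})$. The same bounds hold for the derivatives of these errors in $(\phi,a^\circ)$ up to order three.

\subsection{Bounds on the quadratic energy}

The quadratic approximation of $\cH$ is
\[
\cS(\phi,a^\circ)=\tfrac12\big\la\nabla_U\phi+\iota a^\circ,\cQ(\nabla_U\phi+\iota a^\circ)\big\ra+\tfrac12\|\Pi\phi\|^2 .
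\]
Put $\cM=\nabla_U^*\cQ\nabla_U+\Pi^*\Pi$, an operator of range at most $N$, and $T=-\cM^{-1}\nabla_U^*\cQ\iota$. Completing the square defines a translation-invariant operator $\cQ^\circ$ by
\begin{equation}\label{square}
\cS(\phi,a^\circ)=\tfrac12\la\phi-Ta^\circ,\cM(\phi-Ta^\circ)\ra+\tfrac12\la a^\circ,\cQ^\circ a^\circ\ra .
\end{equation}
We shall use the discrete Poincar\'e, trace and Sobolev inequalities. For a function $f$ with mean $\bar f$ on a block $B$, and $d\ge3$, they give
\begin{equation}\label{poincare}
N^{-2}\sum_B|f|^2+N^{-1}\sum_{\partial B}|f|^2+\max_B|f|^2\le C\Big(\sum_B|\nabla f|^2+N^{d-2}|\bar f|^2\Big).
\end{equation}
Here $\partial B$ is the inner boundary, and $\nabla f$ involves only links inside $B$.

\begin{lemma}\label{gauss}
\begin{itemize}
\item[(i)] We have $c\lambda^{-1}N^{-2}\le\cM\le C\lambda$. If $w_z=\exp(-\dist(z,x)/(\lambda^3N))$ for some site $x$, then
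\[
\la w^2\psi,\cM\psi\ra\ge c\lambda^{-1}N^{-2}\|w\psi\|^2\qquad\text{for all }\psi\in\ell^2 .
\]
\item[(ii)] We have $c\lambda^{-1}\le\cQ^\circ\le C\lambda\log N$. At a distance of $t$ blocks, the kernels of $T$ and $\cQ^\circ$ are at most $N^{O(1)}e^{-t/\lambda^3}$.
\item[(iii)] We have $\|Ta^\circ\|_\infty\le\beta^{o(1)}N^{-(d-2)/2}\|a^\circ\|_\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Inside a block $|\nabla_U\phi|=|\nabla\check\phi|$. So \eqref{poincare} gives $\cM\ge c\lambda^{-1}(\nabla_U^*\nabla_U+N^{-2})$. The upper bound is clear. The weighted bound follows by the argument of Combes and Thomas \cite{CT}. Conjugation by $w^{\pm1}$ changes $\nabla_U$, $\cQ$ and $\Pi^*\Pi$ by at most $C\lambda^{-3}N^{-1}$, $\beta^{o(1)}N^{-1}$ and $C\lambda^{-3}N^{-2}$ in norm. It therefore changes the quadratic form of $\cM$ by at most $C\lambda^{-2}(\nabla_U^*\nabla_U+N^{-2})$.

(ii) By (i), $|(\cM^{-1}g)_x|\le C\lambda N^2\|wg\|$, which gives the decay. On each of the $N^{d-1}$ links from $B_y$ to $B_{y+e_i}$,
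\[
N^{-(d-2)/2}|a^\circ_{y,i}|\le|(\nabla_U\phi+\iota a^\circ)_{x,i}|+|\phi_x|+|\phi_{x+e_i}|.
\]
Squaring, summing and using \eqref{poincare}, we get $\|a^\circ\|^2\le C\lambda\cS(\phi,a^\circ)$ for every $\phi$.

For the upper bound fix a link $(y,i)$. For $x\in B_y$ let $t=N-1-\dot x_i$, and let $t'$ be one plus the distance from $x$ to the other $2d-1$ faces of $B_y$. Put $f=t'/(t+t')$ in $B_y$ and $f=0$ outside, and take $\phi_x=N^{-(d-2)/2}f(x)U^{-\dot x}a^\circ_{y,i}U^{\dot x}$. Then $\nabla_U\phi$ cancels the contribution of this link to $\iota a^\circ$. On all other links the increment of $f$ is at most $C/(t+t')$, and at most $CjN^{d-2}$ sites have $t+t'=j$. So $\cS\le C\lambda\log N\,|a^\circ_{y,i}|^2$. The test functions of different links have bounded overlap, and we add them.

(iii) By the decay it suffices to treat $a^\circ$ of norm one supported on one link. Put $\phi=Ta^\circ$ and $g=\Pi^*\Pi\phi$, so that $\nabla_U^*\cQ\nabla_U\phi=-\nabla_U^*\cQ\iota a^\circ-g$. The conjugations by $U_1,\dots,U_d$ are commuting isometries of $\fg$, and we diagonalize them over $\mathbb C$. The symbol of $\nabla_U$ is bounded below by $c\,\sigma(k)$, where $\sigma$ is the distance to a set of at most $\dim G$ points of the dual torus. With $\mathcal F$ denoting the Fourier transform,
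\[
|\mathcal F\phi|\le C\lambda^2\big(\sigma^{-1}|\mathcal F\iota a^\circ|+\sigma^{-2}|\mathcal Fg|\big).
\]
Now $N^{(d-2)/2}\iota a^\circ$ is a bounded combination of plane waves restricted to a face. Likewise $N^{(d+2)/2}g$ is a combination of plane waves restricted to blocks. Its coefficients have total size $C\sum_y|(\Pi\phi)_y|\le\beta^{o(1)}$, by (ii).

A wave on a block has a transform with supremum $N^d$ and $L^1$ norm at most $C\log^dN$. Splitting at $\sigma=1/N$, we see that the integral of its modulus against $\sigma^{-2}$ is at most $CN^2\log^dN$. A wave on a face has a transform with supremum $N^{d-1}$ and $L^1$ norm at most $C\log^{d-1}N$, which does not depend on the normal frequency. We split in the same way, and on $\{\sigma\ge1/N\}$ we integrate over the normal frequency first. The integral against $\sigma^{-1}$ is then at most $C\log^dN$. This bounds $\|\mathcal F\phi\|_{L^1}$ as required.
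\end{proof}

\subsection{Relaxation and mixing}

Fix a quiet set $\Omega'$, and let $\Omega$ be the union of its blocks. The \emph{background} is $\bar\phi=T(a^\circ\mathbf 1_{\Omega'})$. By Lemma \ref{gauss} and \eqref{compare}, $\|\bar\phi\|_\infty\le pN^{-1/3}$. A site $x\in\Omega$ is \emph{$M$-calm} if $b_x=0$ and $|\phi_x-\bar\phi_x|\le M$.

To \emph{resample} a set $D$ of fine sites means to draw from $\mu'(\cdot\,|V',b')$ conditioned on $(h,b)$ outside $D$ and on $\xi$ outside $D[N]$. We put $\rho=\lambda^4N$.

\begin{lemma}\label{cell}
Let $\#D\le N^{d+1}$, $D[3N]\subset\Omega$, $E\subset\Z^d$ and $1\le M\le p^{1/2}$. Suppose that all sites of $D[N]\setminus(D\cup E)$ are $M$-calm, and resample $D$.
\begin{itemize}
\item[(i)] With probability at least $1-e^{-N/2}$, all sites of $D\setminus E[\rho]$ are $N^{O(1)}M$-calm.
\item[(ii)] On $D\setminus E[\rho]$, the law of $(\phi-\bar\phi,b)$ is within $\beta^{-1/7}$ in total variation of the law of $(\zeta,0)$, where $\zeta$ is Gaussian. The covariance of $\zeta$ is at least $c/\lambda$ and depends only on $D$ and $E$. Its mean is a linear function, depending only on $D$ and $E$, of the values of $\phi-\bar\phi$ on $D[N]\setminus(D\cup E)$.
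\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: flags.} Join two flagged sites if their distance is at most $r$. Suppose that $x\in D\setminus E[N]$ is flagged, and let $\Gamma$ be its cluster. By \eqref{flag} there are at most $3^dN^{1/4}$ flags in $x[N]$, so $\Gamma[r]\subset x[N/2]$. In particular $\Gamma\subset D$. Removing the flags of $\Gamma$ preserves \eqref{flag}. By (B) with $V=\tilde V$, it multiplies the weight by at least $\exp((P/4\lambda-1)\#\Gamma)$. There are at most $(2N)^{dj}$ possible clusters with $j$ sites. Summing over $\Gamma$ and $x$, we find that $D\setminus E[N]$ contains a flag with probability at most $e^{-N}$. We condition on the complementary event.

\emph{Step 2: the size of $\phi$.} Let $D_1=D\setminus E[2N]$, and condition on $(h,b)$ outside $D_1$. There is no flag in $D_1[N]$. By (A) with $j=1$ and \eqref{linear}, the law of $\phi|_{D_1}$ has density $1+O(\beta^{-1/6})$ with respect to the probability measure proportional to $e^{-\cS}d\phi$ on the convex set
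\[
\mathcal C=\{|\phi_x|\le p/8d\text{ for all }x\in D_1\}.
\]
Let $\phi^*$ minimize $\cS$ on $\mathcal C$, with the given values outside $D_1$. By convexity and the substitution $\phi\mapsto(\phi+\phi^*)/2$, the mean of $\exp(\frac12(\cS(\phi)-\cS(\phi^*)))$ is at most $2^{\dim\mathcal C}$. Also $\cS(\phi)-\cS(\phi^*)\ge\frac12\la\phi-\phi^*,\cM(\phi-\phi^*)\ra$ on $\mathcal C$. Hence $\|\phi-\phi^*\|\le N^{O(1)}$ with probability at least $1-e^{-N}$.

Put $\psi=\phi^*-\bar\phi$, and let $w$ be the weight of Lemma \ref{gauss} centered at $x\in D_1$. Since $\phi^*-tw^2\mathbf 1_{D_1}\psi\in\mathcal C$ for $0\le t\le1$, minimality gives $\la w^2\mathbf 1_{D_1}\psi,\cM\psi\ra\le0$. Lemma \ref{gauss}(i), applied to $\mathbf 1_{D_1}\psi$, then yields
\begin{equation}\label{boundary}
|\psi_x|\le C\lambda^2N^2\,\|w\mathbf 1_{D_1[N]\setminus D_1}\psi\| .
\end{equation}
The boundary values of $\psi$ are at most $M$ outside $E[2N]$ and at most $p$ inside. So all sites of $D\setminus E[\rho/4]$ are $N^{O(1)}M$-calm with probability at least $1-e^{-N/2}$. This proves (i).

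\emph{Step 3: the law of $\phi$.} Let $D_2=D\setminus E[\rho/2]$, and condition further on the variables outside $D_2$. Up to negligible probability, all sites of $D_2[N]\setminus D_2$ are $N^{O(1)}M$-calm. Consider the Gaussian measure proportional to $e^{-\cS}d\phi$ on $D_2$, without the constraint. Its mean satisfies \eqref{boundary} with $D_2$ in place of $D_1$, and its covariance lies between $c/\lambda$ and $C\lambda N^2$. So it violates the constraint with negligible probability. By \eqref{boundary} and linearity, the boundary values in $E[\rho/2]$ make a negligible contribution to the mean of $\phi-\bar\phi$ on $D\setminus E[\rho]$. Dropping this contribution gives (ii).
\end{proof}

Taking $D=x[2\rho]$ and $E=D^c$, we obtain for every boundary condition
\begin{equation}\label{calm}
\mu'\big(x\text{ is not }N^{O(1)}\text{-calm}\,\big|\,V',b'\big)\le e^{-N/2}\qquad\text{if }x[3\rho]\subset\Omega .
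\end{equation}

\begin{lemma}\label{mixing}
The new system satisfies (C), even with $\lambda^6$ in place of $r'$ and with quiet in place of regular.
\end{lemma}

\begin{proof}
We use a block dynamics, in the spirit of \cite{MO}, and the Poisson coupling of \cite[Proposition 4]{AS}. This coupling draws from all probability densities on a given measure space with one source of randomness. Any two of the draws differ with probability at most twice the total variation distance of their laws.

Let $L=\lceil\lambda^5\rceil N$. For $j=0,\dots,d$, let $\mathcal W_j$ be the set of fine sites with some coordinate within $3N$ of $jL+(d+1)L\Z$. Its complement is a union of cubes, the cells of round $j$. Define
\[
E_0=\Z^d,\qquad E_{j+1}=(E_j\cap\mathcal W_j)[\rho].
\]
A site of $E_{d+1}$ would lie within $(d+1)\rho$ of each of the $d+1$ sets $\mathcal W_j$. For two of them the same coordinate would be responsible, which is impossible since $\rho\ll L$. So $E_{d+1}=\emptyset$.

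In round $j$ we resample every cell $D$ with $D[N]\subset\Lambda$. We first draw $(h,b)$ on $D\setminus E_{j+1}$ by the Poisson coupling, and then draw the remaining variables. Different cells do not interact, and we use independent randomness for each. If the conditional law is undefined we do nothing; this is a null event and never happens on unflagged blocks. After the $d+1$ rounds we apply $F_\Lambda(V(h,V'),\cdot)$ to $\xi$. The resulting map preserves the coarse flags and every $\mu'(\cdot\,|V',b')$, and has a range of at most $C\lambda^5$ blocks.

Take two inputs for which $\Omega'=y[2C\lambda^5]$ is quiet. Only a bounded number of cells can influence $B_y[N]$, and we consider only these. We claim that before round $j$ the two configurations $(h,b)$ agree and are $N^{O(1)}$-calm at all relevant sites outside $E_j$, except with probability $C\beta^{-1/7}$. For $j=0$ there is nothing to prove. In round $j$ the values of $(h,b)$ on $\mathcal W_j$ do not change, and in each cell Lemma \ref{cell} applies with $E=E_j\cap\mathcal W_j$. This proves the claim for $j+1$.

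After the last round the two configurations $(h,b)$ therefore agree and carry no flag on $B_y[N]$. By (C), the two values of $\xi'_y$ finally differ with probability at most $C\beta^{-1/7}+N^d\beta^{-1}\le\beta^{-1/8}$. We compose $20$ independent copies of the map. As in \eqref{iterate}, the probability becomes $\beta^{-5/2+o(1)}\le1/\beta'$, and the range is less than $\lambda^6$.
\end{proof}

In particular, Lemma \ref{local} holds for the new system with $\lambda^6$ in place of $r'$ and with quiet in place of regular.

\subsection{Small fields}

The next lemma contains the contraction which drives the iteration.

\begin{lemma}\label{derivatives}
Let $S'=\{y_1,\dots,y_j\}$ with $j\le3$, and let $\Omega'=S'[\lambda^8]$ be quiet. With derivatives taken in $a^\circ$, and with $a^\circ$ replaced by $0$ outside $\Omega'$ in the quadratic form,
\[
\Big|\partial_{y_1}\cdots\partial_{y_j}\Big(W'-\frac12\la a^\circ,\cQ^\circ a^\circ\ra\Big)\Big|\le
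\begin{cases}\beta^{-1/6}&\text{if }j=1,2,\\ \frac12\beta'^{-1/4}&\text{if }j=3.\end{cases}
\]
\end{lemma}

\begin{proof}
By Lemmas \ref{local} and \ref{gauss}(ii) we may assume that $S'$ has diameter at most $50\lambda^6$. Let $D=(Ny_1)[\lambda^7N]$. For an increment $t$ of $a^\circ$ supported in $S'$, put $\psi_t=\mathbf 1_DTt$. It differs negligibly from $Tt$. Let
\[
\chi(\phi,b)=\mathbf 1\{b=0\text{ on }D[N]\}\prod_{x\in D}\chi_1(\phi_x/p),
\]
where $\chi_1$ is a smooth cutoff, equal to $1$ on the ball of radius $1/32d$ and to $0$ outside the ball of radius $1/16d$. In \eqref{effective} at the point $a^\circ+t$ we insert $\chi(\phi-\psi_t,b)$ and $1-\chi(\phi-\psi_t,b)$. This gives $e^{-W'}=Z_1(t)+Z_2(t)$.

We differentiate $Z_2$ at fixed $(h,\xi)$. Up to order three this produces factors of size at most $C\beta'^{12}$. At $t=0$ the integrand vanishes if all sites of $D[N]$ are $N^{O(1)}$-calm. By \eqref{calm}, $Z_2$ and its derivatives at $t=0$ are negligible compared with $Z_1(0)$. The derivatives of $Z_1$ are at most $C\beta'^{12}Z_1(0)$. So we may replace $W'$ by $-\log Z_1$.

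In $Z_1$ we substitute $\phi\mapsto\phi+\psi_t$. By \eqref{square}, the increment of $\cS$ from $(\phi,a^\circ)$ to $(\phi+Tt,a^\circ+t)$ does not depend on $\phi$. Therefore
\begin{equation}\label{shift}
-\log\frac{Z_1(t)}{Z_1(0)}=\la\cQ^\circ a^\circ,t\ra+\frac12\la t,\cQ^\circ t\ra-\log\E_1e^{-\cR(t)},
\end{equation}
where $\E_1$ is an expectation which does not depend on $t$. Here $\cR(t)$ is the increment of $W-\frac12\la a,\cQ a\ra$, plus terms coming from \eqref{linear}, from the Haar density and from the truncation of $Tt$. The derivatives of these additional terms are $O(\beta^{-1/3})$.

On the support of $\chi$ the set $D[N/2]$ is regular, so (A) and Lemma \ref{local} apply. The first two derivatives of $\cR$ are thus at most $N^{O(1)}\beta^{-1/5}$. For a unit increment $t$ at $y_i$, the derivative of $a$ is $\alpha^i=(\nabla_UT+\iota)t$, up to $N^{O(1)}\beta^{-2/5}$. By Lemma \ref{gauss},
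\[
\|\alpha^i\|^2\le\lambda\la t,\cQ^\circ t\ra\le\beta^{o(1)},\qquad\|\alpha^i\|_\infty\le\beta^{o(1)}N^{-(d-2)/2}.
\]
The third derivative of $\cR$ is consequently at most
\[
\beta^{-1/4}\sum_{\mathrm{diam}\{x_1,x_2,x_3\}\le50r}|\alpha^1_{x_1}||\alpha^2_{x_2}||\alpha^3_{x_3}|+C\beta^{-1/3}\le\beta^{-1/4+o(1)}N^{-(d-2)/2}.
\]
Since $\cR(0)=0$, a derivative at $t=0$ of the last term of \eqref{shift} is the mean of the same derivative of $\cR$, plus cumulants of at least two lower derivatives. These cumulants are at most $N^{O(1)}\beta^{-2/5}$. As $\beta'^{-1/4}=\beta^{-1/4}N^{-(d-2)/4}$, the lemma follows.
\end{proof}

\begin{lemma}\label{recenter}
There are $s\in\ft^d$ with $|s|\le1$, and an operator $\cQ'$ with the required range and bounds, such that the new system with $U_i'=\exp(s_i/\sqrt{\beta'})U_i^N$ satisfies (A). Moreover $\sum_z|\cQ'_{0,z}-\cQ^\circ_{0,z}|\le\beta^{-1/7}$.
\end{lemma}

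\begin{proof}
Fix $\Lambda'=0[r']$, a boundary condition, and $b'=0$. For $s$ in the unit ball of $\ft^d$, let $g(s)\in\fg^d$ be the gradient of $W'$ in $a_0^\circ$ at the constant field $a^\circ\equiv s$. Conjugation by $\Sigma$ fixes this field and changes only the boundary condition. So by Lemma \ref{local}, $g(s)$ is within $C\beta^{-6}$ of its average over $\Sigma$, which is its projection on $\ft^d$. For $|s|=1$, Lemmas \ref{derivatives} and \ref{gauss}(ii) give $\la g(s),s\ra\ge c\lambda^{-1}-C\beta^{-1/6}>0$. By Brouwer's theorem the projection vanishes at some $s$, and there $|g(s)|\le C\beta^{-6}$. This defines $U'$.

On $p'$-small fields the two coordinates satisfy $a^\circ=a'+s+O(\beta^{-2/5})$ in $C^3$. The case $j=3$ of (A) therefore follows from Lemma \ref{derivatives}.

For $\dist(y,z)\le r'$, let $\cQ'_{y,z}$ be the second derivative of $W'$ in $a'_y$ and $a'_z$ at $(U',0)$, computed in the volume $\{y,z\}[r']$ with a fixed constant boundary condition. Let $\cQ'_{y,z}=0$ otherwise. This operator is symmetric and translation invariant. Lemma \ref{derivatives} gives the stated bound on $\cQ'-\cQ^\circ$. Hence $1/\lambda'\le\cQ'\le\lambda'$, by Lemma \ref{gauss}(ii) and \eqref{compare}.

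It remains to prove (A) for $j=1,2$. By Lemma \ref{local} we may take $\Lambda'$ as large as we like and assume that the environment is $(U',0)$ outside $\{y_1,\dots,y_j\}[r']$. By the same lemma, the quantities to be bounded are $O(\beta^{-6})$ at $a'=0$. Taylor's formula and the case $j=3$ bound them by $\beta'^{-1/4+o(1)}p'^2\le\beta'^{-1/5}$.
\end{proof}

\subsection{Large fields}

We first prove (B) for the new system with a larger additive error, and then reduce that error.

\begin{lemma}\label{crude}
Let $S'$, $(V',b')$ and $(\tilde V',\tilde b')$ satisfy the assumptions of (B) for the new system. Then
\[
W'(V',b')-W'(\tilde V',\tilde b')\ge\la\cQ'\tilde a',a'-\tilde a'\ra+\frac{\cE'}{\lambda'}-N^{O(1)}\#S' .
\]
\end{lemma}

\begin{proof}
We write $\mathcal N$ for any quantity of the form $N^{O(1)}\#S'$. Let $D$ be the union of the blocks of $S'[\lambda^5]$. Replace $\tilde a^\circ$ by $0$ outside $S'[r']$, and put $\bar\phi=T\tilde a^\circ$.

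\emph{Step 1: erasing $D$.} The set $S'[r']\setminus S'$ is quiet for $(V',b')$, and its background differs negligibly from $\bar\phi$ outside $D$. By \eqref{calm} and Markov's inequality, the event
\begin{equation}\label{collar}
\sum_{x\in D[N]\setminus D}|\phi_x-\bar\phi_x|^2\le\mathcal N
\end{equation}
has probability at least $1/2$ under $\mu'(\cdot\,|V',b')$. Let $(h,b)$ be compatible with $b'$ and satisfy \eqref{collar}.

Let $\tilde h=h$ outside $D$. On $D$ let $\tilde h=\exp(\tilde\phi/\sqrt\beta)$, where $\tilde\phi$ is any field with $|\tilde\phi_x-\bar\phi_x|\le1$. Let $S$ consist of $D[1]$ and of all flagged sites which are joined to $D[1]$ through flagged sites by steps of length at most $r$. By \eqref{flag}, $S[r]\subset D[N/2]$. Let $\tilde b$ be obtained from $b$ by removing the flags in $S$. Then $(\tilde h,\tilde b)$ is compatible with $\tilde b'$, and $\tilde b=0$ on $S[r]$. With $V=V(h,V')$ and $\tilde V=V(\tilde h,\tilde V')$, property (B) gives
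\begin{equation}\label{fineB}
W(V,b)-W(\tilde V,\tilde b)\ge\la\cQ\tilde a,a-\tilde a\ra+\frac\cE{4\lambda}-\mathcal N .
\end{equation}
For $B_y\subset D$, let $\gamma_y$ be the point of $G$ nearest to $\tilde m_y$. Then $|\tilde m_y-\gamma_y|\le Cp^2/\beta$. All elements of $G$ have the same norm, so \eqref{laplace} gives
\begin{equation}\label{pin}
\Theta(m_y)-\Theta(\tilde m_y)=\beta'\la m_y-\tilde m_y,\gamma_y-1\ra+\cP_y+O(\log\beta),
\end{equation}
where $\cP_y=\frac12\beta'\big(|m_y-\gamma_y|^2-\dist(m_y,G)^2\big)\ge0$. Put $\cP=\sum_y\cP_y$.

\emph{Step 2: the positive terms.} Let $\delta_x=\sqrt\beta\,U^{\dot x}(h_x-\tilde h_x)U^{-\dot x}$, and put
\[
\cX=\sum_y\sum_{B_y}\big(|\nabla\delta|^2+N^{-2}|\delta|^2\big).
\]
We claim that
\begin{equation}\label{positive}
\cX+\cE'\le C(\cE+\cP)+\mathcal N .
\end{equation}
On each link, \eqref{links} gives
\begin{equation}\label{subtract}
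(h_x-\tilde h_x)\tilde V+h_x(V-\tilde V)=(V^0-\tilde V^0)h_{x+e_i}+\tilde V^0(h_{x+e_i}-\tilde h_{x+e_i}).
\end{equation}
Inside the blocks of $D$ we have $V^0=\tilde V^0=U_i$ and $|\tilde V-U_i|\le p\beta^{-1/2}$. Hence $\sum_y\sum_{B_y}|\nabla\delta|^2\le2\cE+o(1)\cX$.

The mean of $\delta$ on $B_y$ is $\bar\delta_y=\sqrt\beta(m_y-\tilde m_y)$, so that
\[
N^{d-2}|\bar\delta_y|^2\le4\cP_y+2\beta'\dist(m_y,G)^2+1 .
\]
By \eqref{poincare} there is $x\in B_y$ with $N^{d-2}|\delta_x-\bar\delta_y|^2\le C\sum_{B_y}|\nabla\delta|^2$. The element $U^{\dot x}h_x\tilde h_x^{-1}U^{-\dot x}\gamma_y$ of $G$ equals $\gamma_y+\beta^{-1/2}\delta_x+O(p\beta^{-1}|\delta_x|)$. Comparing it with $m_y=\tilde m_y+\beta^{-1/2}\bar\delta_y$, we get
\[
\beta'\dist(m_y,G)^2\le C\sum_{B_y}|\nabla\delta|^2+\beta^{-1/2}|\delta_x|^2+1 .
\]
These bounds and \eqref{poincare} give \eqref{positive} for $\cX$.

On the links between blocks, \eqref{subtract} gives $\sqrt\beta|V'_{y,i}-\tilde V'_{y,i}|\le\sqrt\beta|V_{x,i}-\tilde V_{x,i}|+|\delta_x|+|\delta_{x+e_i}|$. Squaring, summing and using \eqref{poincare}, we obtain $\beta'\|V'-\tilde V'\|^2\le C(\cE+\cX)$. Finally let $y\in S'$ be flagged. Either $B_y$ contains more than $N^{1/4}$ flags, which contribute $PN^{1/4}\ge P'$ to $\cE$. Or $|\delta_x|\ge cp$ at some $x\in B_y$, and then by \eqref{poincare} the block contributes $cp^2\ge cP'$ to $\cX$. This proves \eqref{positive}.

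\emph{Step 3: the linear terms.} Let $\Delta=|\delta_x|+|\delta_{x+e_i}|+\sqrt\beta|V^0_{x,i}-\tilde V^0_{x,i}|$. Since $\Log$ is smooth on all of $G$, Taylor's formula gives, however large $\Delta$ is,
\[
(a-\tilde a)_{x,i}=\big(\nabla_U(\phi-\tilde\phi)+\iota(a^\circ-\tilde a^\circ)\big)_{x,i}+O\big(\beta^{-1/2}(p+\Delta)\Delta\big).
\]
In the same way $\sqrt\beta(h_x-\tilde h_x)=\phi_x-\tilde\phi_x+O(\beta^{-1/2}(p+\Delta)\Delta)$. We also have \eqref{linear} for $\tilde a$, and $\sqrt{\beta'}(\gamma_y-1)=(\Pi\tilde\phi)_y+O(\beta^{-2/5})$. So, up to an error $\beta^{-1/3}(\cX+\cE')+\mathcal N$, the linear terms of \eqref{fineB} and \eqref{pin} add up to the derivative of $\cS$ at $(\tilde\phi,\tilde a^\circ)$ in the direction $(\phi-\tilde\phi,a^\circ-\tilde a^\circ)$. Here $a^\circ-\tilde a^\circ$ is understood to vanish outside $S'$.

This derivative involves $\tilde\phi$ only on $D[N]$. By \eqref{collar}, replacing $\tilde\phi$ by $\bar\phi$ in the base point changes it by at most $(\mathcal N(\cX+\cE'))^{1/2}$. By \eqref{square}, the result is $\la\cQ^\circ\tilde a^\circ,a^\circ-\tilde a^\circ\ra$. On $S'$ we have $|\cQ^\circ\tilde a^\circ-\cQ'\tilde a'|\le N$, by Lemma \ref{recenter}. Moreover $a^\circ-\tilde a^\circ$ and $a'-\tilde a'$ differ by at most $C|V'-\tilde V'|$. Hence the last pairing equals $\la\cQ'\tilde a',a'-\tilde a'\ra$ up to $(\mathcal N\cE')^{1/2}$. We absorb all these errors by \eqref{positive} and Young's inequality, and obtain
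\begin{equation}\label{gain}
\cH(h,b;V')-\cH(\tilde h,\tilde b;\tilde V')\ge\la\cQ'\tilde a',a'-\tilde a'\ra+c\lambda^{-1}\cE'-\mathcal N .
\end{equation}

\emph{Step 4: integration.} The event \eqref{collar} carries at least half of the integral \eqref{effective} for $(V',b')$. We apply \eqref{gain} on it and average over $\tilde h|_D$. The allowed values of $\tilde h|_D$ have Haar measure at least $\beta^{-C\#D}$, the values of $h|_D$ have measure at most one, and each $\tilde b$ comes from at most $2^{\#D[N]}$ configurations $b$. These factors are at most $e^{\mathcal N}$. Since $c/\lambda\ge1/\lambda'$, the lemma follows.
\end{proof}

\begin{lemma}\label{large}
The new system satisfies (B).
\end{lemma}

\begin{proof}
All objects in this proof belong to the new system, and we drop the primes. The additive error in Lemma \ref{crude} is at most $p^{1/4}$ per site. We apply that lemma only near the large fields, where this error can be absorbed.

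Let $\Gamma=\{x\in S:\cE_x\ge P\}$. The set $S[r]\setminus\Gamma$ is regular for both environments. Let $\varepsilon_j$ be the sum of $\cE_x$ over $S\cap\Gamma[jr]$. For $j\le2\lambda^7$ we have $\#\Gamma[jr]\le\beta^{o(1)}\#\Gamma$, and hence
\[
P\,\#\Gamma\le\varepsilon_0\le\varepsilon_j\le\beta^{o(1)}\varepsilon_0 .
\]
Since $(1+\lambda^{-6})^{\lambda^7}\ge e^{\lambda/2}$, there is $1\le j\le\lambda^7$ with $\varepsilon_{j+1}-\varepsilon_j\le\lambda^{-6}\varepsilon_j$. Put $S_1=S\cap\Gamma[jr]$ and $S_2=S\setminus S_1$, and split $a-\tilde a=\alpha_1+\alpha_2$ accordingly.

We first move $a$ to $\tilde a$ on $S_2$ along a segment. By (A), this lowers $W$ by at least
\[
\la\cQ\tilde a,\alpha_2\ra+\la\cQ\alpha_1,\alpha_2\ra+\frac1{2\lambda}\sum_{x\in S_2}\cE_x-\#S_2 .
\]
Since $\cQ$ has range $r$, we have $|\la\cQ\alpha_1,\alpha_2\ra|\le C\lambda(\varepsilon_j(\varepsilon_{j+1}-\varepsilon_j))^{1/2}\le C\lambda^{-2}\varepsilon_j$. We then apply Lemma \ref{crude} to $S_1$. This lowers $W$ by at least $\la\cQ\tilde a,\alpha_1\ra+\varepsilon_j/\lambda-p^{1/4}\#S_1$. Finally $p^{1/4}\#S_1\le\beta^{o(1)}p^{1/4}\varepsilon_j/P\le\lambda^{-2}\varepsilon_j$. Adding the two bounds gives (B).
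\end{proof}

This completes the proof of Proposition \ref{step}.

\section{Main results: long-range order and the helical phase}

We first turn property (B) into a bound on Gibbs states.

\begin{lemma}\label{energy}
Every translation-invariant Gibbs state of a controlled system satisfies
\[
\E\big[\beta|(\dY)_0-U|^2+P\,b(\xi_0)\big]\le\lambda^3 .
\]
\end{lemma}

\begin{proof}
Let $S$ be a cube of side $L$, let $\Lambda=S[r]$, and condition on the configuration outside $\Lambda$. In this proof the constants in $O(L^{d-1})$ may depend on the system. The density of $(Y,b)|_\Lambda$ is proportional to $\exp(-W(\dY,b)+O(L^{d-1}))$. Replacing the environment by $(U,0)$ outside $S$ changes $W$ by $O(L^{d-1})$. So (B) with $\tilde V=U$ gives
\[
W(\dY,b)\ge W(U,0)+\cE/4\lambda-L^d-O(L^{d-1}).
\]
The frames with $|Y_x-U^x|\le\beta^{-1/2}$ on $\Lambda$ have Haar measure at least $\beta^{-C\#\Lambda}$. For them (A) gives $W(\dY,0)\le W(U,0)+C\lambda L^d+O(L^{d-1})$. Therefore $\E e^{\cE/4\lambda}\le\exp(C\lambda L^d+O(L^{d-1}))$. We apply Jensen's inequality, divide by $L^d$ and let $L\to\infty$.
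\end{proof}

\begin{theorem}\label{general}
Let $d\ge3$. There is $\beta_0=\beta_0(d,G,\Sigma,K)$ such that the following holds for every $\beta\ge\beta_0$ and every $K$-admissible pair $(\Phi,U)$. There is $U_*\in(\exp\ft)^d$ with $|U_*-U|\le\beta^{-1/2}$ such that:
\begin{itemize}
\item[(i)] every translation-invariant Gibbs state of the frame model satisfies
\[
\sup_x\E\,|Y_0^{-1}Y_x-U_*^x|^2\le\beta^{-9/10};
\]
\item[(ii)] there is a Gibbs state with $\sup_x\E\,|Y_x-U_*^x|^2\le4\beta^{-9/10}$;
\item[(iii)] the law of $\dY$ is the same in all translation-invariant Gibbs states. In particular, exactly one Gibbs state is invariant under translations and under $G$.
\end{itemize}
\end{theorem}

\begin{proof}
Lemma \ref{start} and Proposition \ref{step} give controlled systems at inverse temperatures $\beta=\beta^{(0)}<\beta^{(1)}<\cdots$, with $\beta^{(k+1)}\ge(\beta^{(k)})^{1+\kappa}$. Let $N_k$ be the block sizes, and put $\ell_k=N_0\cdots N_{k-1}$. The reference fields are $\exp A_k$, where $A_k\in\ft^d$ and $|A_{k+1}-N_kA_k|\le(\beta^{(k+1)})^{-1/2}$. So $A_k/\ell_k$ converges to some $A_*$, and
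\begin{equation}\label{pitchbound}
|\ell_kA_*-A_k|\le2(\beta^{(k)})^{-1/2}/N_k .
\end{equation}
We put $U_*=\exp A_*$. Starting from a translation-invariant Gibbs state and applying \eqref{kernel} repeatedly, we get frames $Y^{(k)}$ on one probability space. Lemma \ref{energy} holds at every level.

(i) Consider one step, with the notation of Section \ref{sec:RG}. Inside a block, $|\check h_{x+e_i}-\check h_x|=|V_{x,i}-U_i|$. So the oscillation of $\check h$ on $B_y$ and $\dist(m_y,G)$ are both at most $C\sum_{x\in B_y}|V_x-U|$. Given $Y$, the density of $Y'_y$ is proportional to $\exp(-\beta'|m_y-1|^2/2)$. Hence the conditional mean of $|m_y-1|^2$ is at most $\dist(m_y,G)^2+C\log\beta/\beta'$. By Lemma \ref{energy},
\[
(\E|h_x-1|^2)^{1/2}\le N^{O(1)}\beta^{-1/2}\le\beta^{-0.49}.
\]
For $x\in\Z^d$ put $x_k=\lfloor x/\ell_k\rfloor$ and $Z_k(x)=Y^{(k)}_{x_k}U_*^{-\ell_kx_k}$. By \eqref{kernel}, \eqref{pitchbound} and the last bound,
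\[
(\E|Z_{k+1}(x)-Z_k(x)|^2)^{1/2}\le C(\beta^{(k)})^{-0.49}.
\]
If $x$ and $z$ have nonnegative coordinates, then $Z_k(x)=Z_k(z)$ for large $k$. Summing over $k$, we obtain
\begin{equation}\label{order}
\E\,|Y_xU_*^{-x}-Y_zU_*^{-z}|^2\le\beta^{-9/10}.
\end{equation}
The left side equals $\E|Y_z^{-1}Y_x-U_*^{x-z}|^2$. By translation invariance, \eqref{order} therefore holds for all $x$ and $z$.

(ii) Translation-invariant Gibbs states exist by compactness. Take one. By the mean ergodic theorem, the averages of $Y_zU_*^{-z}$ over large cubes converge in $L^2$ to a tail-measurable matrix $\bar Y$. By \eqref{order}, $\E|Y_xU_*^{-x}-\bar Y|^2\le\beta^{-9/10}$. Let $\gamma$ be a Borel choice of a point of $G$ nearest to $\bar Y$. Then $|Y_xU_*^{-x}-\gamma|\le2|Y_xU_*^{-x}-\bar Y|$. Since $\gamma$ is tail measurable and the energy is $G$-invariant, the law of $\gamma^{-1}Y$ is a Gibbs state. It has the required property.

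(iii) Consider the step from level $k$ to level $k+1$, again with the notation of Section \ref{sec:RG}, and let $k\to\infty$. By Lemma \ref{energy} and Markov's inequality, with probability $1-o(1)$ the set $\Omega'=0[\lambda^5]$ is unflagged and $V'$ is $N^{1/10}$-small on it. In that case $\|\bar\phi\|_\infty\le N^{-1/3}$.

Let $x$ be a site at the center of $B_0$, and apply Lemma \ref{cell}(ii) with $D=x[2\rho]$ and $E=D^c$. The field $\zeta$ is centered, and its law does not depend on the Gibbs state. The set $x[21r]$ has $\beta^{o(1)}$ sites, and the covariance of $\zeta$ is at least $c/\lambda$. So the shift by $\bar\phi$ changes its law on this set by $o(1)$ in total variation. On $x[20r]$ the field $V$ is a function of $\phi$ alone. Hence the law of $(V,b)$ on $x[20r]$ is the same in all translation-invariant Gibbs states, up to $o(1)$. By Lemma \ref{local}(i), so is the law of the hidden spin $\xi_x$ of level $k$. This spin determines the original link variables inside a cube of side $\ell_k$. By translation invariance, the law of $\dY$ is the same in all these states.

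In a $G$-invariant state, $Y_0$ is uniform and independent of $\dY$, which gives uniqueness. Existence follows by averaging over $G$.
\end{proof}

We now return to helimagnets. For $n=2$, the third component of the helix below is to be omitted.

\begin{theorem}\label{helical}
Let $d\ge3$ and $n\in\{2,3\}$, and assume (J). There is $\beta_0$ such that for every $\beta\ge\beta_0$ there is $q_\beta\in\R^d$, with $|q_\beta-q|\le\beta^{-1/2}$, for which the model \eqref{HJ} has the following properties.
\begin{itemize}
\item[(i)] Every translation-invariant Gibbs state satisfies
\[
\sup_x\E\,|u_0\cdot u_x-\cos q_\beta\cdot x|^2\le\beta^{-9/10}.
\]
\item[(ii)] For every $R\in O(n)$ there is a Gibbs state with
\[
\sup_x\E\,\big|u_x-R(\cos q_\beta\cdot x,\ \sin q_\beta\cdot x,\ 0)\big|^2\le4\beta^{-9/10}.
\]
If $n=3$ and $R\in SO(3)$, the vector chirality in this state satisfies
\[
\sup_{x,i}\E\,|u_x\times u_{x+e_i}-\sin q_{\beta,i}\,R\be_3|^2\le16\beta^{-9/10}.
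\]
\item[(iii)] Exactly one Gibbs state is invariant under translations and under $O(n)$.
\end{itemize}
\end{theorem}

\begin{proof}
We apply Theorem \ref{general} to the frame model of Proposition \ref{reduction}. The function $\Phi$ depends on $\beta$, but $K$ does not. The group $\exp\ft$ consists of the rotations in the plane of $\be_1,\be_2$, so $U_*^x$ is the rotation by $q_\beta\cdot x$ for some $q_\beta$ as stated. The claims follow from $u_x=Y_x\be_1$, the $O(n)$ symmetry and the triangle inequality.
\end{proof}

Finally we show that the helical XY model has phases of every prescribed pitch in $(0,\pi/2)$, and in particular incommensurate ones.

\begin{corollary}\label{pitch}
Let $d\ge3$, $n\in\{2,3\}$ and $J_1,J_2>0$, and let $\mathcal I\subset(0,\pi/2)$ be a compact interval. There is $\beta_0$ such that for every $\beta\ge\beta_0$ and every $\vartheta\in\mathcal I$ there is $J_0\in(0,4J_1)$ for which the conclusions of Theorem \ref{helical} hold for \eqref{HXY} with $q_\beta=(\vartheta,0,\dots,0)$.
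\end{corollary}

\begin{proof}
Let $J_0=4J_1\cos q_1$, where $q_1$ ranges over a compact subinterval of $(0,\pi/2)$ which contains $\mathcal I$ in its interior. For \eqref{HXY} the representation \eqref{sos} is explicit, so $K$ and $\beta_0$ can be chosen uniformly in this range. Fix $\beta\ge\beta_0$.

If $k\ne\pm k'$ modulo $2\pi\Z^d$, the mean of $(\cos k\cdot x-\cos k'\cdot x)^2$ over $\Z^d$ is at least $1$. So $q_\beta$ is the only vector near $q$ for which the bound in Theorem \ref{helical}(i) holds in some translation-invariant Gibbs state. The energy is invariant under the reflections $x_i\mapsto-x_i$. Hence $q_{\beta,i}=0$ for $i\ge2$.

Along a convergent sequence of values of $J_0$, weak limits of translation-invariant Gibbs states are translation-invariant Gibbs states of the limiting model, and the bound in (i) passes to the limit. Therefore $q_{\beta,1}$ is a continuous function of $q_1$. Since $|q_{\beta,1}-q_1|\le\beta^{-1/2}$, it takes every value in $\mathcal I$ when $\beta_0$ is large.
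\end{proof}

\end{document}
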